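# Analyticity of the survival probability and the edge speed of the supercritical contact process

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the contact process on $\mathbb Z^d$, $d\ge1$. We show that its survival probability, and every cylinder probability of its upper invariant measure, is an analytic function of the infection rate throughout the supercritical phase. For $d=1$ the edge speed is analytic as well. The same results hold for oriented percolation. This settles the oriented counterpart of a question of Kesten, which Georgakopoulos and Panagiotis answered for unoriented percolation.

## 1. Introduction

The question treated here is whether the contact process can have a second singularity, of any order, above its critical point.

The process takes values in $\{0,1\}^{\mathbb Z^d}$. An infected site heals at rate 1, and a healthy site becomes infected at rate $\lambda$ times its number of infected nearest neighbours.

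We use the Harris construction on the whole time axis, with law $\mathbb P_\lambda$. Each line $\{x\}\times\mathbb R$ carries a Poisson process of recovery marks of rate 1. Each ordered pair of neighbours carries a Poisson process of arrows of rate $\lambda$. We write $(x,s)\to(y,t)$ if one can travel from $(x,s)$ to $(y,t)$ by moving up the lines and along arrows without meeting a recovery mark.

Let $\tau^A$ be the time at which the descendants of $A\times\{0\}$ die out, and put
$$\tau=\tau^{\{0\}},\qquad \theta(\lambda)=\mathbb P_\lambda(\tau=\infty),\qquad \lambda_c=\inf\{\lambda:\theta(\lambda)>0\}.$$
The upper invariant measure $\nu_\lambda$ is the law of the set of sites $x$ such that $(x,0)$ is reached from arbitrarily early times. Time reversal gives $\theta(\lambda)=\nu_\lambda(\eta(0)=1)$.

For $d=1$, let $r_t$ be the rightmost site reached at time $t$ from $(-\infty,0]\times\{0\}$. Then $r_t/t$ converges, almost surely and in mean, to the edge speed $\alpha(\lambda)$. See [13, 14] for these facts.

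**Theorem 1.1.** *Let $d\ge1$ and $\lambda>\lambda_c$. There are $\delta,C>0$ such that, for every finite $A\subset\mathbb Z^d$, the function $\mu\mapsto\nu_\mu(\eta\equiv1\text{ on }A)$ extends holomorphically to the disc $|z-\lambda|<\delta$, where its modulus is at most $C^{|A|}$. In particular, $\theta$ and all cylinder probabilities of the upper invariant measure are analytic on $(\lambda_c,\infty)$.*

**Theorem 1.2.** *For $d=1$, the edge speed $\alpha$ is analytic on $(\lambda_c,\infty)$.*

**Theorem 1.3.** *Consider oriented bond percolation with parameter $p$ on either of the following lattices:*

*(a) the square lattice $\{(x,n):x+n\text{ even}\}$, with bonds from $(x,n)$ to $(x\pm1,n+1)$;*

*(b) $\mathbb Z^d\times\mathbb Z$, $d\geq 1$, with bonds from $(x,n)$ to $(y,n+1)$ whenever $\|x-y\|_1\le1$.*

*The percolation probability is analytic on $(p_c,1)$. In case (a), so is the edge speed.*

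For unoriented percolation, the analyticity of $\theta$ is a question going back to Kesten [11]. It was settled on $\mathbb Z^d$ by Georgakopoulos and Panagiotis [9] and on nonamenable transitive graphs by Hermon and Hutchcroft [10]; see also [17]. In the oriented setting, the best earlier results we know of give infinite differentiability. On the square lattice these are due to Durrett [3] for $\theta$ and to Zhang [19] for $\alpha$. We know of no earlier proof of analyticity on the whole supercritical interval, even for $d=1$.

The difficulty is the following. Passing to a complex parameter costs a factor exponential in the volume on which an event depends, whereas a large finite cluster has a cost of surface order only. In [9] this is overcome by inclusion–exclusion over separating surfaces made of atypical boxes, so that each surface pays for its own size. In an oriented model, the sides of a finite cluster are ordinary fronts, and only its top need be atypical. Many separating surfaces can share one top, and their union can be far larger than its cost.

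Our remedy is the descendancy barrier, with which Andjel, Mountford, Pimentel and Valesin [1], building on [16], proved tightness of the one-dimensional interface. A barrier is a region in which every infection descends from a prescribed source. It stands in for planarity, since a path that crosses it brings nothing new. We surround each hole of the stationary process by a closed barrier. The hole can then be erased without changing anything outside it, so holes found later are disjoint from it and must pay for themselves.

The proof has two parts. Section 2 turns the barriers into an expansion, in the spirit of the contour equations of Minlos and Sinai [15], and proves Theorem 1.1. Section 3 combines the resulting bound with an interpolation argument to prove Theorem 1.2. The changes needed for Theorem 1.3 are listed in Section 4.

## 2. Analyticity of $\theta$

### 2.1. Good cells

Fix $\lambda>\lambda_c$, write $\mathbb P=\mathbb P_\lambda$, and measure distances in the supremum norm. We use two known estimates: there are $a,c,C>0$ such that, for all $t\ge0$,
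$$\mathbb P(t<\tau<\infty)\le Ce^{-ct},\tag{2.1}$$
$$\mathbb P\big(\tau=\infty,\ \mathbb Z^d\times\{0\}\to(y,t),\ (0,0)\not\to(y,t)\big)\le Ce^{-ct}\quad\text{if }|y|\le at.\tag{2.2}$$
They originate in [5], and hold for all $\lambda>\lambda_c$ thanks to the construction of Bezuidenhout and Grimmett [2]. See [4], or [7, Proposition 5] and [8].

We encode the Harris construction in a directed graph $G$. Its vertices are the endpoints of arrows and the points of $\mathbb Z^d\times\mathbb Z$. Each arrow is an edge. Two consecutive vertices on a line are joined by an upward edge if no recovery mark lies between them.

Call a directed graph *admissible* if it is acyclic, its vertices form a locally finite subset of $\mathbb Z^d\times\mathbb R$, its edges have length at most 1, and time does not decrease along edges. Almost surely $G$ is admissible. Its law is unchanged when time and all edges are reversed, so each estimate of this subsection has a backward version.

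**Lemma 2.1.** *There is an integer $\kappa$ such that, for all $\mu\le2\lambda$ and all integers $T\ge1$, the $\mathbb P_\mu$-probability that some path of $G$ starts in $\{0\}\times[0,1]$, ends by time $T$ and has more than $\kappa T$ edges is at most $e^{-T}$.*

*Proof.* Ignore recovery marks and extend the path down to $(0,0)$. A path meeting $j$ arrow times has at most $2j+T$ edges. A line meets arrows at rate $4d\mu$, and at each of them a path has at most two ways to continue. So the probability that some path meets $j$ arrow times by time $T$ is at most $(8d\mu T)^j/j!$. Take $j=\lceil(\kappa-1)T/2\rceil$ with $\kappa$ large. ∎

In particular, infinite paths have infinite duration.

Given an integer $L\ge2$, identify $b\in\mathbb Z^{d+1}$ with the *cell* $Lb+(-L,0]^{d+1}$. Distances between cells are distances between their indices. Cells at distance 1 are *adjacent*, and connectivity of sets of cells refers to this adjacency. Two points within distance $L$ lie in equal or adjacent cells.

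In an admissible graph, a vertex is *old* if a path with $L$ edges ends at it, and *fertile* if such a path starts from it. Descendants of old vertices are old.

Fix an integer $K$ with $a(K-2)\ge4$, and put
$$k=K+1,\qquad u_0=(0,\dots,0,K),\qquad U=u_0+\{-1,0,1\}^{d+1}.$$
A cell $b$ is *good* if:

- (G1) it contains a vertex that is both old and fertile;
- (G2) for each $u\in U$, every fertile vertex of $b$ is joined to every old vertex of $b+u$ by a path with at most $\kappa(K+3)L$ edges.

Otherwise it is *bad*. Assign each arrow to the cell of its tail. In $G$, goodness of $b$ depends only on the arrows and marks in cells within some distance $\rho$ of $b$, where $\rho$ does not depend on $L$.

**Lemma 2.2.** *In $G$, $\mathbb P(b\text{ is bad})\to0$ as $L\to\infty$.*

*Proof.* A point of $\mathbb Z^{d+1}$ has infinite forward and backward paths with probability $\theta(\lambda)^2>0$. By ergodicity, (G1) holds with probability tending to 1.

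For (G2) we discard polynomially many events, each exponentially unlikely in $L$. Let $v\in b$ be fertile and $w\in b+u$ be old.

By Lemma 2.1, a path with $L$ edges from $v$ lasts for a time at least $L/\kappa-2$. By (2.1), its first vertex $v'$ at an integer time has an infinite forward path. Likewise, follow a path with $L$ edges backward from $w$. Its first vertex $w'$ at an integer time has an infinite backward path.

The points $v'$ and $w'$ are at least $(K-2)L$ apart in time and at most $4L$ apart in space. So (2.2) gives $v\to v'\to w'\to w$. This path lasts at most $(K+2)L$, and Lemma 2.1 bounds its number of edges. ∎

### 2.2. Barriers around holes

This subsection is deterministic and concerns any admissible graph.

Let $D$ be a finite set of cells. Let $W_D$ consist of the old vertices outside $D$ together with all their descendants. All vertices of $W_D$ are old, and $W_D$ increases when $D$ decreases.

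A cell is *$D$-clean* if it is outside $D$, or if it contains an old vertex and all its old vertices belong to $W_D$. The other cells are *$D$-dirty*. A *hole of $D$* is a connected component of the set of $D$-dirty cells.

For a nonempty connected set $H\subset D$, put
$$\partial H=\{b\in H:b\text{ is adjacent to }H^c\},\qquad B_D(H)=\{b\in D\setminus H:b\text{ is adjacent to }H\}.$$
If $H$ is a hole, then $B_D(H)$ is clean. This is our barrier. Let $E_D(H)$ be the event that:

- (E1) every cell of $H$ is $H$-dirty;
- (E2) every cell of $B_D(H)$ contains an old vertex, and every old vertex in these cells has a parent in $W_H$.

**Lemma 2.3.** *The set $H$ is a hole of $D$ if and only if $E_D(H)$ occurs and all cells of $B_D(H)$ are $(D\setminus H)$-clean. In that case*
$$W_D=W_H\cap W_{D\setminus H},\tag{2.3}$$
*and a cell outside $H$ is $D$-clean exactly when it is $(D\setminus H)$-clean.*

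*Proof.* Suppose $H$ is a hole. Then every old vertex in a cell of $H^c$ adjacent to $H$ belongs to $W_D$. Each vertex of $W_H$ lying in $H$ descends from such a vertex. So $W_H$ and $W_D$ agree in $H$, which gives (E1).

The cells of $B_D(H)$ are $D$-clean, and hence $(D\setminus H)$-clean. Their old vertices lie in $D$ and belong to $W_D$, so they have parents in $W_D\subset W_H$. This gives (E2).

Conversely, suppose that $E_D(H)$ occurs and $B_D(H)$ is $(D\setminus H)$-clean. Then
$$\text{every old vertex in }H\text{, or in a cell adjacent to }H\text{, belongs to }W_{D\setminus H}.\tag{2.4}$$
Put $V=W_H\cap W_{D\setminus H}$, so that $W_D\subset V$. We claim that each $v\in V$ lying in $D$ has a parent in $V$.

- If $v$ lies in $H$, it has a parent in $W_H$. By (2.4), this parent is in $V$.
- If $v$ lies in $D\setminus H$, it has a parent $v'\in W_{D\setminus H}$. If $v'$ is outside $H$, then $v'\in W_H$, so $v'\in V$.
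- In the remaining case $v'$ is in $H$, so $v$ lies in $B_D(H)$. By (E2), $v$ has a parent $v''\in W_H$. Since $|v''-v'|\le2\le L$, (2.4) gives $v''\in V$.

The graph is acyclic and $D$ contains finitely many vertices. Following parents in $V$ therefore leads to an old vertex outside $D$. This proves (2.3).

By (2.3), $W_D$ agrees with $W_H$ in $H$ and with $W_{D\setminus H}$ outside $H$. So $H$ is $D$-dirty, $B_D(H)$ is $D$-clean, and the last assertion holds. ∎

The event $E_D(H)$ may depend on the whole interior of $H$, so we split it further. For $M\subset H$, let $E_D(H,M)$ be the event that $E_D(H)$ occurs and $M$ is exactly the set of cells of $H$ that meet $W_H$. The *support* of $(H,M)$ is
$$\Gamma=M\cup\partial H.$$
It is the interface between the barrier and the empty part of the hole.

**Lemma 2.4.** *Suppose that $D^c$ is connected.*

*(i) The event $E_D(H,M)$ is determined by the graph in the cells within distance 3 of $\Gamma$. On this event, so is the part of $W_H$ lying in $H$.*

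*(ii) If $E_D(H,M)$ occurs, then $\Gamma$ is connected.*

*(iii) If $E_D(H,M)$ occurs, then at least $|\Gamma|/C_1$ bad cells lie within distance $k$ of $\Gamma$, where $C_1$ depends only on $d$ and $K$.*

*Proof.* (i) Consider paths with at least one edge which start at an old vertex outside $H$ and afterwards stay in $M$. Let $V_M$ be the set of their endpoints. The cells of $H$ meeting $W_H$ are exactly those of $M$ if and only if both of the following hold:

- each cell of $M$ meets $V_M$;
- no edge enters $H\setminus M$ from $V_M$ or from an old vertex outside $H$.

In that case $V_M$ is the part of $W_H$ lying in $H$, and the cells of $H\setminus M$ are automatically $H$-dirty. These two conditions, dirtiness of the cells of $M$, and (E2) can all be checked within distance 3 of $\Gamma$.

(ii) For a component $I$ of $H^c$, let $\partial_I$ be the set of cells of $H$ adjacent to $I$. We first show that $\partial_I$ is connected, by the argument of Timár [18].

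Suppose not. Then the adjacency edges between $I$ and $I^c$ split into two nonempty classes, with no triangle containing an edge of each. Every triangle then contains an even number of edges of the first class. So does every cycle, since cycles are sums of triangles modulo 2. But $I$ and $I^c$ are both connected, so some cycle contains exactly one edge of each class, a contradiction.

Each cell of $M$ is joined within $M$ to some $\partial_I$, by a path as in (i). Let $I_0$ be the component of $H^c$ containing $D^c$. Let $X$ be the union of the components $I$ for which $\partial_I$ is not joined to $\partial_{I_0}$ within $\Gamma$. It remains to show that $X$ is empty.

Suppose it is not. Then $X\subset D$ is finite, and we consider its lowest layer of cells in the time direction. The cell directly below any of these belongs to $H$. So this layer lies in $B_D(H)$ and, by (E2), contains old vertices. Choose one of them, $v$, that has no old proper ancestor in $X$. Let $I$ be the component containing $v$.

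By (E2), $v$ has a parent $v'\in W_H$. This parent is old, so it is not in $X$, and therefore it lies in $H$. It is reached through cells of $M$ from an old vertex in some component $I'$ of $H^c$. By the choice of $v$, the component $I'$ is not part of $X$. These cells of $M$ join $\partial_{I'}$ to $\partial_I$, contradicting $I\subset X$.

(iii) Let $\mathcal B$ be the set of bad cells within distance $k$ of $\Gamma$.

Suppose that $u\in U$, $b\notin H$ and $b+u\in H$. Both cells are within distance $k$ of $\partial H$. If both were good, then $b$ would contain a fertile vertex of $W_H$, and (G1) and (G2) would make $b+u$ $H$-clean. This contradicts (E1). Hence
$$|(H-u)\setminus H|\le2|\mathcal B|.$$
Since $H$ and $H-u$ have the same finite size, $|H\,\triangle\,(H-u)|\le4|\mathcal B|$. Each $e\in\{-1,0,1\}^{d+1}$ is a difference of two elements of $U$, so $|H\,\triangle\,(H-e)|\le8|\mathcal B|$. Consequently
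$$|\partial H|\le8\cdot3^{d+1}|\mathcal B|.$$

Now take $b'\in M\setminus\partial H$ and a vertex $w\in W_H$ in $b'$. A path to $w$ from an old vertex outside $H$ has more than $L$ edges. The vertex $L$ edges before $w$ on this path is fertile, belongs to $W_H$, and lies in a cell $b$ with $|b-b'|\le1$.

If $b$ and $b+u_0$ are both good, then $b+u_0$ is $H$-clean, and so lies outside $H$. Thus in every case $b'$ is within distance $k$ of $\partial H\cup\mathcal B$. It follows that
$$|\Gamma|\le(2k+1)^{d+1}(|\partial H|+|\mathcal B|),$$
which proves (iii). ∎

### 2.3. Proof of analyticity of $\theta$

A *contour* is a pair $(H,M)$, with $H$ finite, nonempty and connected and $M\subset H$, whose support $\Gamma$ is connected. Its *size* is $|\Gamma|$.

Put $q=3^{d+1}$. At most $(2^{q+1}q^2)^n$ contours of size $n$ have a given cell in their support. Indeed, there are at most $q^{2n}$ choices for $\Gamma$ and $2^n$ for $M$. There are at most $2^{qn}$ choices for the adjacency edges leaving $H$, and these edges determine $H$. With $s=2^{-2q-2}q^{-2}$ we therefore have, for every cell $b$,
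$$\sum_{(H,M):\,b\in\Gamma}(2^qs)^{|\Gamma|}\le1.\tag{2.5}$$

**Lemma 2.5.** *Let $D$ be a box of cells whose top layer has time index 0, and let $A\subset\mathbb Z^d\times\{0\}$ be finite. There is a finite expansion*
$$\mathbf 1\{A\subset W_D\}=\sum_i\pm\mathbf 1_{E_i},$$
*valid for all admissible graphs having the points of $A$ as vertices. Each term carries a list of contours with disjoint supports, of total size $n_i$, and the following hold.*

*(i) The event $E_i$ is determined by the graph within distance 3 of these supports and of the cells meeting $A$.*

*(ii) On $E_i$, each of these contours satisfies the conclusion of Lemma 2.4(iii).*

*(iii) $\sum_i s^{n_i}\le2^{|A|}$.*

*Proof.* We expand the more general indicator
$$J(D,S,A)=\mathbf 1\{\text{all cells of }S\text{ are }D\text{-clean, and }A\subset W_D\}.$$
Here $D$ is any finite set with connected complement and $S\subset D$. We require that every cell of $S$, and every cell of $D$ meeting $A$, be adjacent to $D^c$. The triple $(D,\varnothing,A)$ of the statement meets these requirements.

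If $A\ne\varnothing$, pick $v\in A$ by a fixed rule and put $A'=A\setminus\{v\}$. If $v$ is old but not in $W_D$, then its cell belongs to a unique hole. By Lemma 2.3,
$$\begin{aligned}J(D,S,A)={}&\mathbf 1\{v\text{ old}\}\,J(D,S,A')\\&-\sum_{(H,M)}\mathbf 1\{E_D(H,M),\ v\text{ old},\ v\notin W_H,\ A'\subset W_H\}\;J(D\setminus H,\,S\cup B_D(H),\,A'),\end{aligned}\tag{2.6}$$
where $H\subset D\setminus S$ contains the cell of $v$.

If $A=\varnothing$ and $S\neq\varnothing$, pick $b\in S$ by a fixed rule and put $S'=S\setminus\{b\}$. In the same way,
$$J(D,S,\varnothing)=J(D,S',\varnothing)-\sum_{(H,M)}\mathbf 1_{E_D(H,M)}\,J(D\setminus H,\,S'\cup B_D(H),\,\varnothing),\tag{2.7}$$
where $b\in H\subset D\setminus S'$.

By Lemma 2.4(ii), both sums may be restricted to contours. In both, the chosen cell is adjacent to $D^c$. It therefore belongs to the support, and $(D\setminus H)^c$ is connected. So all the new triples meet our requirements.

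Iterate (2.6) and (2.7). The vector $(|D|,|A|,|S|)$ decreases lexicographically at each step, so every branch ends at some $J(D',\varnothing,\varnothing)=1$. Along a branch the sets $H$ are disjoint, because each is removed from the domain when it appears. Properties (i) and (ii) now follow from Lemma 2.4.

For (iii), we show by induction that the expansion of $J(D,S,A)$ satisfies $\sum_is^{n_i}\le2^j$, where $j=|S|+|A|$. This is clear for $j=0$. Otherwise, since $|B_D(H)|\le q|\Gamma|$, either recursion bounds the sum by
$$2^{j-1}+\sum_{(H,M)}s^{|\Gamma|}\,2^{j-1+q|\Gamma|},$$
which is at most $2^j$ by (2.5). ∎

The next bound allows $G$ to be altered in some cells. This freedom is needed only in Section 3.

**Proposition 2.6.** *There are $L$, $C$ and $0<\delta<(\lambda-\lambda_c)/2$ with the following property. Let $D$ and $A$ be as in Lemma 2.5. Let $G'$ be a random admissible graph having the points of $A$ as vertices, and suppose that:*

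- *the restriction of $G'$ to any set of cells is determined by the Harris construction in those cells and their neighbours;*
- *apart from a deterministic set of $m$ cells, each cell within distance $k$ of $D$ is good for $G'$ exactly when it is good for $G$.*

*Then $\mu\mapsto\mathbb P_\mu(A\subset W_D\text{ in }G')$ extends to an entire function whose modulus is at most $C^{|A|+m}$ for $|z-\lambda|\le\delta$.*

*Proof.* Let $E$ be an event determined by a set $\Sigma$ of $j$ cells. Let $N$ be the number of arrows in $\Sigma$, and put $h=2dL^{d+1}$. Under $\mathbb P$, the variable $N$ is Poisson with mean $\lambda hj$. The entire function
$$\mathbb P_z(E)=\mathbb E\big[\mathbf 1_E\,(z/\lambda)^Ne^{-(z-\lambda)hj}\big]$$
equals $\mathbb P_\mu(E)$ at $z=\mu>0$. The weight multiplying $\mathbf 1_E$ has second absolute moment $\exp(hj|z-\lambda|^2/\lambda)$. By the Cauchy–Schwarz inequality,
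$$|\mathbb P_z(E)|\le e^{j}\,\mathbb P(E)^{1/2}\qquad\text{if }|z-\lambda|^2\le\lambda/h.\tag{2.8}$$

Apply Lemma 2.5 to $G'$. The event $E_i$ is determined by at most $9^{d+1}(n_i+|A|)$ cells.

Put $C_2=(2k+1)^{d+1}$ and $C_3=(4\rho+1)^{d+1}$. At most $C_2n_i$ cells lie within distance $k$ of the supports of the $i$th term. Since these supports are disjoint, each cell is within distance $k$ of at most $C_2$ of them. On $E_i$, at least $n_i/(C_1C_2)-m$ of these cells are therefore bad for $G$.

Among those bad cells, a fraction at least $1/C_3$ can be chosen at mutual distances greater than $2\rho$. Such cells are bad independently. If $\mathbb P(b\text{ is bad})\le\varepsilon<1$, a union bound gives
$$\mathbb P(E_i)\le2^{C_2n_i}\,\varepsilon^{\,n_i/(C_1C_2C_3)-m/C_3}.$$

None of $C_1,C_2,C_3,s$ depends on $L$. Choose $\varepsilon$ so small that
$$e^{9^{d+1}}\,2^{C_2/2}\,\varepsilon^{1/(2C_1C_2C_3)}\le s.$$
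Then choose $L$ by Lemma 2.2, and finally choose $\delta$ small enough for (2.8) to apply. For $|z-\lambda|\le\delta$ we obtain
$$\sum_i|\mathbb P_z(E_i)|\le e^{9^{d+1}|A|}\,\varepsilon^{-m}\sum_is^{n_i}\le\big(2e^{9^{d+1}}\big)^{|A|}\varepsilon^{-m}.\qquad∎$$

*Proof of Theorem 1.1.* Let $D_N=\{-N,\dots,N\}^d\times\{-N,\dots,0\}$. The sets $W_{D_N}$ decrease with $N$.

A vertex at time 0 belongs to all of them if and only if it has an infinite backward path. One direction is König's lemma. The other holds because all vertices of such a path are old. Thus, for real $\mu\in(\lambda-\delta,\lambda+\delta)$,
$$\mathbb P_\mu(A\times\{0\}\subset W_{D_N})\longrightarrow\nu_\mu(\eta\equiv1\text{ on }A).$$

Apply Proposition 2.6 with $G'=G$ and $m=0$. The left-hand sides extend to holomorphic functions bounded by $C^{|A|}$ on a disc that does not depend on $N$ or $A$. Vitali's theorem gives the required extension of the limit. The other cylinder probabilities follow by inclusion–exclusion. ∎

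## 3. Analyticity of $\alpha$

Let $d=1$, take $\delta$ from Proposition 2.6, and put $\mathcal I=[\lambda-\delta,\lambda+\delta]$. The constants in this section may change from line to line, but they are uniform over $\mu\in\mathcal I$.

Estimate (2.1) holds uniformly on $\mathcal I$ by [7, Proposition 5]. We also use
$$\mathbb P_\mu(\tau^A<\infty)\le Ce^{-c|A|}.\tag{3.1}$$
This is in [14, Theorem I.2.30], and it is uniform on $\mathcal I$ by monotonicity.

For $n\ge1$ put $\ell=3\kappa n$. Let $\hat r_n$ be the rightmost site reached at time $n$ from $[-\ell,0]\times\{0\}$ by a path staying in $[-\ell,\ell]$. Put $\hat r_n=-\ell$ if there is no such site. Define
$$f_n(\mu)=\mathbb E_\mu\hat r_n,\qquad g_n=f_{n+2}-2f_{n+1}+f_n.$$

**Lemma 3.1.** *On $\mathcal I$ we have $|g_n|\le Ce^{-cn}$ and $\alpha=f_2-f_1+\sum_{n\ge1}g_n$.*

*Proof.* Let $j\ge2\kappa n$. If $r_n>j$, then a path from some site $x\le0$ moves more than $j+|x|$ by time $n$. If $r_n<-j$, then either the descendants of $[-j/2,0]\times\{0\}$ die out, or one of their paths moves more than $j/2$ by time $n$. Lemma 2.1 and (3.1) give
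$$\mathbb P_\mu(|r_n|>j)\le Ce^{-cj},\qquad\text{and hence}\qquad \mathbb E_\mu r_n^2\le Cn^2.$$

Suppose that $|r_n|\le2\kappa n$, and that no path ending in $[-2\kappa n,2\kappa n]\times\{n\}$ has more than $\kappa n$ edges after time 0. Then $\hat r_n=r_n$. By the backward version of Lemma 2.1 and the Cauchy–Schwarz inequality,
$$|f_n(\mu)-\mathbb E_\mu r_n|\le Ce^{-cn}.\tag{3.2}$$

We next use a restart argument, as in [3, 12]. Start the process from any infinite set whose maximum is 0, and keep the notation $r_t$ for its right edge. Put $\sigma_0=0$, and let $\sigma_{j+1}$ be the time at which the descendants of $(r_{\sigma_j},\sigma_j)$ die out.

By the strong Markov property, these successive clusters are, after translation, independent copies of the cluster of the origin, up to the first one that survives. Let $\sigma$ be the last finite $\sigma_j$. By (2.1) and $\theta(\mu)\ge\theta(\lambda-\delta)>0$,
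$$\mathbb P_\mu(\sigma>n)\le Ce^{-cn}.$$

Nearest-neighbour paths cannot cross without meeting. So after time $\sigma$, the edge $r_t$ is the right edge of the surviving cluster. The law of
$$\big(\sigma,\ (r_{\sigma+t}-r_\sigma)_{t\ge0}\big)$$
therefore does not depend on the initial set. On $\{\sigma\le n\}$, this pair determines $r_{n+1}-r_n$.

Apply this to the half-line and to the configuration at time 1 seen from its edge. It shows that, for the process started from the half-line, the laws of $r_{n+1}-r_n$ and $r_{n+2}-r_{n+1}$ are within $Ce^{-cn}$ in total variation. The second moment bound and (3.2) now give $|g_n|\le Ce^{-cn}$.

Thus $f_{n+1}-f_n$ converges. Its limit is $\lim f_n/n=\alpha$. ∎

**Lemma 3.2.** *The function $f_n$ extends to an entire function with $|f_n(z)|\le C^n$ for $|z-\lambda|\le\delta$.*

*Proof.* Shift time by $-n$, and let $\Lambda=[-\ell,\ell]\times[-n,0]$. Form $G'$ as follows. Restrict $G$ to $\Lambda$. Then, below each point of $([-\ell,0]\cap\mathbb Z)\times\{-n\}$, attach an infinite chain of upward edges of length 1.

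Let $D$ be the box of cells meeting $\Lambda$. In $G'$, a vertex at time 0 belongs to $W_D$ exactly when it is reached inside $\Lambda$ from $[-\ell,0]\times\{-n\}$.

Among cells within distance $k$ of $D$, goodness can differ between $G$ and $G'$ only within a bounded distance of the boundary of $\Lambda$. So Proposition 2.6 applies with $m\le Cn$. For each $A\subset([-\ell,\ell]\cap\mathbb Z)\times\{0\}$, it bounds the extension of $\mathbb P_\mu(A\subset W_D\text{ in }G')$ by $C^n$.

Finally,
$$f_n(\mu)=-\ell+\sum_{x=-\ell+1}^{\ell}\mathbb P_\mu(\hat r_n\ge x).$$
By inclusion–exclusion, each summand is a signed sum of at most $2^{2\ell}$ of the probabilities just bounded. ∎

*Proof of Theorem 1.2.* By Lemmas 3.1 and 3.2, there are $c,C>0$ such that
$$\log|g_n|\le Cn\ \text{ on the disc }|z-\lambda|\le\delta,\qquad \log|g_n|\le C-cn\ \text{ on its diameter }\mathcal I.$$
Let $\omega(z)$ be the harmonic measure of $\mathcal I$ seen from $z$ in the half-disc containing $z$, with $\omega=1$ on $\mathcal I$. Since $\log|g_n|$ is subharmonic,
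$$\log|g_n(z)|\le\omega(z)(C-cn)+(1-\omega(z))\,Cn.$$
As $z\to\lambda$, we have $\omega(z)\to1$. So on a smaller disc, independent of $n$, the right-hand side is at most $C-cn/2$.

The series $f_2-f_1+\sum_ng_n$ converges uniformly on this disc. Its sum is holomorphic and agrees with $\alpha$ at real points. ∎

## 4. Oriented percolation

*Proof of Theorem 1.3.* Let $G$ be the graph of open bonds, and take $L$ even. Only the inputs to the preceding proofs change.

Every edge now lasts one unit of time, so Lemma 2.1 holds with $\kappa=1$. Estimates (2.1) and (2.2), for vertices $(y,t)$ of the lattice, are known in both cases. In case (a) they follow from Sections 3, 11 and 12 of [3]. In case (b) they are in [6, Section 2].

The likelihood ratio of a single bond is $z/p$ if it is open and $(1-z)/(1-p)$ if it is closed. Its second absolute moment is
$$1+\frac{|z-p|^2}{p(1-p)}.$$
Hence (2.8) holds for $z$ close enough to $p\in(p_c,1)$. The rest of Section 2 is unchanged.

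In case (a), estimate (3.1) is in [3, Section 10], and Section 3 also needs (2.1) to be locally uniform in $p$. Let $l_j$ be the left edge of the process started from $[0,\infty)$. Then
$$\{n<\tau<\infty\}\subset\{r_j<0\text{ or }l_j>0\text{ for some }j>n\}.$$
The event on the right is decreasing, and its probability is exponentially small in $n$ by [3, Section 11]. This gives the uniformity. Section 3 then applies, with sites restricted to the appropriate parity. ∎
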